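\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{An exact scheme of finite expected cost for the stochastic Allen--Cahn equation
and other semilinear SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In [Wang, Stoch. Proc. Appl. 130:6271--6299, 2020] and subsequent works, fully discrete schemes
with successively higher algebraic convergence rates were obtained for the stochastic Allen--Cahn
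equation with additive space-time white noise. We show that, for the purpose of sampling the
solution, the discretization error can be removed altogether. We construct an explicit randomized
scheme that returns the first $N$ Fourier coefficients of the solution at prescribed times
\emph{exactly}, at a cost that is $O(N)$ in every $L^p(\Omega)$. Finitely many point values are
also sampled exactly, at a cost with finite moments of all orders. These results follow from a
theorem on parabolic SPDEs with polynomial nonlinearity which requires no monotonicity, gradient
structure or smallness. The theorem also gives exact samples of Fourier coefficients, at finite
expected cost, for the stochastic Burgers and two-dimensional Navier--Stokes equations.

\medskip\noindent
\textbf{MSC:} 65C30, 60H35, 60H15, 65C05.\\
\textbf{Keywords:} stochastic Allen--Cahn equation, space-time white noise, exact simulation,
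Girsanov transformation, stochastic cascade.
\end{abstract}

\section{Introduction}

A basic question in the numerical analysis of stochastic partial differential equations (SPDEs) is
how much work is needed to simulate the solution to a given accuracy. The standard test case, which
combines rough noise with a super-linearly growing drift, is the stochastic Allen--Cahn equation
\begin{equation}\label{eq:AC}
\partial_t X=\partial_y^2X+f(X)+\dot W \ \text{ on } (0,T]\times(0,1),\qquad
X(t,0)=X(t,1)=0,\qquad X(0)=u_0 .
\end{equation}
Here $\dot W$ is space-time white noise and $f$ is a polynomial of odd degree with negative leading
coefficient, for instance $f(v)=v-v^3$.

We prove that \eqref{eq:AC} can be simulated with no discretization error. Let $H=L^2(0,1)$ and let
$P_N$ be the projection onto the first $N$ sine modes. We construct an algorithm and, on its
probability space, a white noise $\dot W$, such that the output $Y^N$ and the solution $X$ driven by
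$\dot W$ satisfy (cf.\ Theorem \ref{thm:AC})
\begin{equation}\label{eq:intro}
Y^N=P_NX(T)\quad\text{almost surely},\qquad
\|\mathrm{cost}\|_{L^p(\Omega)}\le C_pN\quad\text{for all }p<\infty .
\end{equation}
Note that $P_NX(T)$ is the projection of the true solution, not a Galerkin approximation. Thus $Y^N$
is the best approximation of $X(T)$ in the range of $P_N$, and its cost is of the order of its
length. Point values $X(T_i,y_k)$ at finitely many times and sites are also sampled exactly, at a
cost with all moments finite. Hence the mean of any square integrable function of these values,
however irregular, can be estimated without bias to root mean square accuracy $\delta$ at expected
cost $O(\delta^{-2})$. The underlying abstract result, Theorem \ref{thm:main}, applies as well to the
stochastic Burgers and two-dimensional Navier--Stokes equations (Theorem \ref{thm:fluid}).

Earlier work on \eqref{eq:AC} gives algebraic rates. We quote them for $M$ time steps and $N$ spatial
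degrees of freedom, ignoring arbitrarily small losses in the exponents. For schemes based on Wiener
increments the rate $M^{-1/4}+N^{-1/2}$ is sharp \cite{DG,BGJK}. Jentzen and Kloeden \cite{JK}
proposed to sample the stochastic convolution instead, and Wang \cite{Wang} proved the rate
$M^{-1/2}+N^{-1/2}$ for a tamed scheme of this kind with cubic $f$. On the torus, Djurdjevac,
Gerencs\'er and Kremp \cite{DGK} reached $M^{-1}+N^{-1/2}$. Recently Anzeletti, Gerencs\'er and Kremp
\cite{AGK} obtained $M^{-1}+N^{-3/2}$ for the error on the spatial grid. In the last three works an
error $\delta$ costs about $\delta^{-4}$, $\delta^{-3}$ and $\delta^{-5/3}$. The lower bounds in
\cite{DG,BGJK,DGK} concern schemes that observe prescribed linear functionals of $\dot W$. They do not
apply here, because the random numbers drawn by our scheme are nonlinear functionals of $\dot W$.

For finite-dimensional diffusions, exact simulation goes back to Beskos and Roberts \cite{BR}, whose
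method needs a gradient drift. Blanchet and Zhang \cite{BZ} removed this restriction, with infinite
expected running time; see \cite{BJL,CCRZ} for recent progress in finite dimensions. We know of no
earlier exact algorithm for the SPDEs treated here.

There are three obstacles to rejection sampling on path space in infinite dimensions. First, the
drift cannot be evaluated: each Fourier coefficient of $f(X(t))$ depends on infinitely many random
variables. Second, the Girsanov density contains infinitely many It\^o integrals. The usual way of
removing them, It\^o's formula for the potential, leads for \eqref{eq:AC} to the divergent term
$\int f'(X)|\partial_yX|^2\,\dd y$. Third, the density is unbounded, all the more so for
super-linear $f$. Our main device is to simulate a different process $Z$, in which the drift
generated at time $r$ is not applied at once but is spread over an interval ending at a deadline
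$\theta(r)$. The deadlines are chosen so that $Z=X$ at the output times. The delay turns the It\^o
integrals into absolutely convergent Lebesgue integrals. It also makes the equation that recovers $X$
from $Z$ solvable by a subcritical branching process, whatever the size of $X$ and $T$. As a result
the logarithm of the density over one step has an unbiased estimator that is bounded by one and uses
finitely many Gaussian variables (Lemma \ref{lem:G}).

Several ingredients are borrowed. Shifting the drift in time before applying Girsanov's theorem was
used by Mattingly and Suidan \cite{MS} to prove absolute continuity. Branching representations in
Fourier space are due to Le Jan and Sznitman \cite{LJS}; see also \cite{BRT}. The Poisson acceptance
step comes from \cite{BR,BPRF}, and localization by stopping from \cite{CH}. Sampling the finitely many
large coefficients of a Gaussian series first is the record-breaker technique of \cite{BCD}. We also
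use randomized telescoping sums \cite{RG} and the Karp--Luby treatment of unions of events \cite{KLM}.

Two limitations should be kept in mind. The scheme generates a solution together with its noise; it
does not approximate the solution for a noise path given in advance. Moreover, our constants are very
large, and we have not implemented the scheme. The result concerns complexity, and we make no claim of
practical efficiency.

Section \ref{sec:setting} states the assumptions and the cost model. Section \ref{sec:linear} treats
the linear equation, which supplies the proposals. The scheme is defined and analyzed in Section
\ref{sec:scheme} and applied to the three equations in Section \ref{sec:appl}.

\section{The stochastic problem and the cost model}\label{sec:setting}

We work in an eigenbasis of the linear part, with coordinates scaled so that the noise has unit
intensity in each of them. The unknown $X=(X_j)_{j\in\N}$ solves
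\begin{equation}\label{eq:mild}
X_j(t)=e^{-\lambda_jt}x_j+\int_0^te^{-\lambda_j(t-r)}F_j(X(r))\,\dd r
+\int_0^te^{-\lambda_j(t-r)}\,\dd W_j(r).
\end{equation}
For $\gamma\in\R$ let $V_\gamma$ be the space of real sequences with
$|v|_\gamma:=\sup_j\lambda_j^\gamma|v_j|<\infty$.

\begin{assumption}[Linear operator]\label{ass:A}
There is $\rho>0$ such that $\lambda_j\ge j^\rho$ for all $j\in\N$.
\end{assumption}

\begin{assumption}[Nonlinearity]\label{ass:F}
There are $\alpha\in(0,\frac12)$, $\beta>-\frac12$, $q\in\N$, $L\ge1$ and a randomized procedure of
bounded cost which, given $j$, returns $c\in\R$, $k\in\{0,\dots,q\}$ and $i_1,\dots,i_k\in\N$ such that
\[
|c|\prod_{l=1}^k\lambda_{i_l}^{-\alpha}\le L\lambda_j^{-\beta}\quad\text{always},\qquad
F_j(v)=\E\Big[c\prod_{l=1}^kv_{i_l}\Big]\quad\text{for all }v\in V_\alpha .
\]
\end{assumption}

Thus $F_j$ is an absolutely convergent sum of monomials, from which one term can be drawn at random.
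If $\Lambda\ge1$ and $|v|_\alpha,|w|_\alpha\le\Lambda$, then
\begin{equation}\label{eq:Lip}
|F(v)|_\beta\le L\Lambda^q,\qquad |F(v)-F(w)|_\beta\le qL\Lambda^{q-1}|v-w|_\alpha .
\end{equation}
We speak of the \emph{summable case} if $\rho(\frac12+\beta)>1$. Equation \eqref{eq:AC} falls under
this case.

\begin{assumption}[Noise process and initial value]\label{ass:W}
$W=(W_j)_{j\in\N}$ is a cylindrical Wiener process, that is, a sequence of independent standard
Brownian motions with respect to a normal filtration. The initial value $x\in V_{1/2}$ is
deterministic.
\end{assumption}

\begin{assumption}[Moment bounds]\label{ass:M}
For every $T>0$, and on every stochastic basis, \eqref{eq:mild} has an adapted solution with
$\E\sup_{t\le T}|X(t)|_\alpha^p<\infty$ for all $p<\infty$.
\end{assumption}

Since $\alpha-\beta<1$, \eqref{eq:Lip} and the singular Gronwall inequality show that solutions
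bounded in $V_\alpha$ are pathwise unique. They are obtained by local Picard iteration, so $X$ is a
fixed measurable function of $W$. The scheme does not use the values of the moments in Assumption
\ref{ass:M}.

Cost is counted in the real number model customary in exact simulation \cite{Dev}. One unit is charged
for an arithmetic operation, a comparison, an integer part, an evaluation of $\exp$, $\log$ or $\sin$,
a uniform random number $U$ in $(0,1)$, a memory access, or an evaluation of $\lambda_j$ or $x_j$. An
algorithm may use finitely many constants that depend on the data, such as $L$ and $|x|_{1/2}$.

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. Costs are added up by the following consequence
of the H\"older and Markov inequalities, which needs no independence. If $n_*$ is a random integer and
$\|\xi_i\1_{\{i<n_*\}}\|_{2p}\le a(i+1)^k$ for all $i\ge0$, then
\begin{equation}\label{eq:sums}
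\Big\|\sum_{i<n_*}\xi_i\Big\|_p\le a\sum_{i\ge0}(i+1)^k\,\PP(n_*>i)^{\frac1{2p}}
\le C_k\,a\,\big(1+\|n_*\|_{2p(k+2)}\big)^{k+1}.
\end{equation}

The random paths below are functions of infinite Gaussian sequences, whose entries are generated only
when needed and then stored. An \emph{estimator} of a functional of these paths is a randomized
procedure whose output has that functional as its conditional mean given the whole sequences.
Different calls use independent auxiliary random numbers, so they are conditionally independent.

\section{Simulation of the stochastic convolution}\label{sec:linear}

\subsection{Infinite Gaussian sequences}

Let $(g_i)_{i\in\N}$ be independent standard Gaussian variables, with density $\varphi$. Fix $\kappa>0$
and put $c_i=Bi^\kappa$, where $B\ge2$ is so large that $e^{-c_i^2/8}\le(i+1)^{-2}$ for all $i$.

For $c\ge1$ and $e^{-c^2/2}\le w\le1$, the procedure $\mathrm{Tail}(c,w)$ draws
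$z=(c^2-2\log U)^{1/2}$. With probability $\sqrt{2/\pi}\,e^{-c^2/2}/(wz)\le1$ it returns $z$ with a
random sign, and otherwise it returns nothing. As $z$ has density $ze^{(c^2-z^2)/2}$ on $(c,\infty)$,
the returned value has the sub-probability density $w^{-1}\varphi(z)\1_{\{|z|>c\}}$.

\begin{lem}\label{lem:seq}
The set $\mathcal I=\{i:|g_i|>c_i\}$ and the values $(g_i)_{i\in\mathcal I}$ can be generated at a
cost with all moments finite. Afterwards any other $g_i$ can be generated on demand, at a cost with a
uniformly geometric tail. Moreover, $\PP(\mathcal I=\emptyset)\ge\frac12$, and
$\Gamma:=\sum_{i\in\mathcal I}|g_i|$ has all moments finite.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:seq}]
Mark each $i$ independently with probability $w_i=(i+1)^{-2}$. The probability of no mark in $(a,b]$ is
$\frac{(a+1)(b+2)}{(a+2)(b+1)}$. So the next mark after $a$, or its absence, is generated by inversion
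at bounded cost. The number of marks has exponential moments and is zero with probability $\frac12$.
Run $\mathrm{Tail}(c_i,w_i)$ at each mark. The indices at which a value is returned, and these values,
have the required law. The other $g_i$ are conditionally independent standard Gaussians conditioned on
$|g_i|\le c_i$, and are generated by rejection. Finally,
$\|\Gamma\|_p\le\sum_i\|g_i\|_{2p}\PP(|g_i|>c_i)^{1/(2p)}<\infty$.
\end{proof}

The next lemma is needed only for point values.

\begin{lem}\label{lem:func}
Let $\mathcal U\subset\N$ be cofinite and let $v_i\in\R^d$, $i\in\mathcal U$, be square summable.
Suppose that $\sum_{i\in\mathcal U}v_iv_i^\top$ is known and that each $v_i$ is available at unit cost.
Then the law of $S=\sum_{i\in\mathcal U}v_ig_i$, conditioned on $|g_i|\le c_i$ for all
$i\in\mathcal U$, can be sampled at a cost whose moments are bounded uniformly in $\mathcal U$ and
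$(v_i)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:func}]
Call $i\in\mathcal U$ a violation if $|g_i|>c_i$. With probability at least $\frac12$ there is none. By
rejection sampling and \eqref{eq:sums}, it suffices to draw the unconditioned Gaussian vector $S$ and
then to reject it with the conditional probability of a violation given $S$.

Let $S_n=\sum_{i\in\mathcal U,\,i>n}v_ig_i$, with covariance $\Sigma_n$, and let
$R_n^2=S_n^\top\Sigma_n^+S_n$, where $+$ denotes the pseudo-inverse. Then $R_n^2$ is chi-squared with
at most $d$ degrees of freedom. Given $S$ and $(g_i)_{i\le n}$, the remaining $g_i$, $i\in\mathcal U$,
are jointly Gaussian with means $m_i=v_i^\top\Sigma_n^+S_n$ and covariances
$\delta_{ii'}-v_i^\top\Sigma_n^+v_{i'}$. Their standard deviations $s_i$ are at most $1$, and
$|m_i|\le R_n$ because $v_i^\top\Sigma_n^+v_i\le1$.

Generate the $g_i$ in order, given $S$, up to the first $n\ge0$ with $R_n\le c_{n+1}/2$. This stopping
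index has all moments finite. Reject if a violation has occurred. Otherwise draw $i=\lfloor1/U\rfloor$,
which has law $w_i'=1/(i(i+1))$. If $i>n$ and $i\in\mathcal U$, run $\mathrm{Tail}(c_i/2,w_i')$. If this
returns $z$, set $g_i=m_i+s_iz$, generate the variables with indices between $n$ and $i$ from their
conditional law, and reject if $i$ is the first violation. In all other cases accept.

A violation at $i>n$ forces $|z|>c_i/2$. Hence the last stage rejects through the index $i$ with
exactly the conditional probability that $i$ is the first violation. Summing over $i$ gives the
required probability. The work for the index $i$ is polynomial in $i$, and it is performed with
probability at most $e^{-c_i^2/8}$.
\end{proof}

\subsection{The stopped stochastic convolution}

From now on fix $\eps>0$ such that
\begin{equation}\label{eq:eps}
4\eps\le\tfrac12-\alpha,\qquad 5\eps\le\tfrac12+\beta,\qquad\text{and, in the summable case,}\quad
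\rho(\tfrac12+\beta-5\eps)\ge1+\eps .
\end{equation}
Put
\[
O_j(r,s)=\int_r^se^{-\lambda_j(s-s')}\,\dd W_j(s'),\qquad
\omega_j(\delta)=\lambda_j^\eps(\delta\wedge\lambda_j^{-1})^{\frac12-2\eps}\le\lambda_j^{-\alpha-\eps},
\]
and write $O_j(I)=O_j(r,s)$ for $I=[r,s]$. Given $\tau\in(0,1]$, the dyadic intervals of level
$\ell\ge0$ are $\tau2^{-\ell}[i-1,i]$, $1\le i\le2^\ell$. Call a pair $(j,I)$, with $I$ dyadic of level
$\ell$, \emph{bad} if
\[
|O_j(I)|>B_1\lambda_j^\eps2^{\eps\ell}|I|^{1/2}.
\]
Let $\zeta$ be the smallest right endpoint of an interval in a bad pair, and $\zeta=\tau$ if there is no
bad pair. We call $\zeta$, together with the path of $O$ on $[0,\zeta]$, a \emph{piece} with horizon
$\tau$.

\begin{lem}\label{lem:piece}
There are $B_1,C_1\ge1$, depending only on $\eps$ and $\rho$, such that the following holds.
\begin{enumerate}
\item[(i)] $\zeta$ is a positive stopping time and $\PP(\zeta=\tau)\ge\frac12$.
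\item[(ii)] One can generate $\zeta$, and then evaluate any $O_j(0,\zeta)$ exactly.
\item[(iii)] For $0\le r\le s\le\zeta$ there is an estimator $\widehat O_j(r,s)$ of $O_j(r,s)$ with
$|\widehat O_j(r,s)|\le C_1\omega_j(s-r)$.
\end{enumerate}
All moments of the costs in (ii) and (iii), and of the dyadic level $\ell_*$ of $\zeta$, are bounded
uniformly in $\tau,j,r,s$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:piece}]
Let $\xi_{j,I}$ be $O_j(I)$ divided by its standard deviation, which is at most $|I|^{1/2}$. Let $I$ be
the $i$-th interval of level $\ell$, with left and right halves $I',I''$, and let
$a=e^{-\lambda_j|I|/2}$. Then
\[
\xi_{j,I}=\frac{a\xi_{j,I'}+\xi_{j,I''}}{\sqrt{1+a^2}},\qquad\text{and we set}\qquad
g_{j,2^\ell+i}=\frac{\xi_{j,I'}-a\xi_{j,I''}}{\sqrt{1+a^2}},\qquad g_{j,1}=\xi_{j,[0,\tau]}.
\]
These transformations are orthogonal. So the $g_{j,k}$ are independent standard Gaussians, and
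$\xi_{j,I}$ is an explicit combination, with coefficients in $[-1,1]$, of $\ell+1$ variables $g_{j,k}$
with $k\le2^\ell$. Enumerate the pairs $(j,k)$ by Cantor's pairing, which gives $(j,k)$ an index at most
$(2jk)^2$, and apply Lemma \ref{lem:seq} with $\kappa=\eps(\rho\wedge1)/4$. For $B_1$ large enough,
\begin{equation}\label{eq:xi}
|\xi_{j,I}|\le(\ell+1)B(2^{\ell+1}j)^{2\kappa}+\Gamma\le\tfrac12B_1\lambda_j^\eps2^{\eps\ell}+\Gamma .
\end{equation}
A bad pair therefore satisfies $j^{\rho\eps}2^{\eps\ell}<2\Gamma$. The number of such pairs is
polynomial in $\Gamma$, and we find $\zeta$ by inspecting them. There is none if $\mathcal I=\emptyset$.
Whether $(j,I)$ is bad is known at the right endpoint of $I$, so $\zeta$ is a stopping time. The
interval $[0,\zeta]$ is a union of at most $\ell_*+1$ dyadic intervals of level at most $\ell_*$, so
$O_j(0,\zeta)$ involves at most $(\ell_*+1)^2$ Gaussian variables. This proves (i) and (ii).

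Let $\mathcal D_\ell$ be the set of maximal dyadic subintervals of $[r,s]$ that have level $\ell$. It has
at most two elements, and by continuity
\begin{equation}\label{eq:chain}
O_j(r,s)=\sum_{\ell\ge0}\ \sum_{I\in\mathcal D_\ell}e^{-\lambda_j(s-\max I)}O_j(I).
\end{equation}
If $s<\zeta$, no pair in this sum is bad. Since $2^{\eps\ell}\le|I|^{-\eps}$, we get
$|O_j(r,s)|\le C\lambda_j^\eps(s-r)^{1/2-\eps}$. This extends to $s=\zeta$ by continuity. Cutting
$[r,s]$ from the right into intervals of length $\lambda_j^{-1}$ and summing a geometric series gives
\begin{equation}\label{eq:holder}
|O_j(r,s)|\le C\lambda_j^\eps\big((s-r)\wedge\lambda_j^{-1}\big)^{\frac12-\eps},
\qquad0\le r\le s\le\zeta .
\end{equation}
To define $\widehat O_j(r,s)$, draw $\ell$ with probability $(1-2^{-\eps})2^{-\eps\ell}$ and return the
$\ell$-th term of \eqref{eq:chain} divided by this probability. The bound in (iii) follows from
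\eqref{eq:holder}, applied to each $I\in\mathcal D_\ell$, and from
$2^{\eps\ell}\le(|I|\wedge\lambda_j^{-1})^{-\eps}$. The call involves $O(\ell+1)$ Gaussian variables.
\end{proof}

By \eqref{eq:xi}, the estimate \eqref{eq:holder} holds on all of $[0,\tau]$ with $C(1+\Gamma)$ in place
of $C$. Covering $[0,T]$ by unit intervals, we obtain for later use
\begin{equation}\label{eq:Omom}
\E\sup_{t\le T}|O(0,t)|_\alpha^p<\infty\qquad\text{for all }p<\infty .
\end{equation}

\section{The exact scheme}\label{sec:scheme}

Let Assumptions \ref{ass:A}--\ref{ass:M} hold. Fix $N\in\N$ and output times $0<T_1<\dots<T_m=T$.
Adding an output time if necessary, we assume $T\ge1$. Define
\[
\psi(\delta)=\eps T^{-\eps}\delta^{\eps-1}\1_{(0,T]}(\delta),\qquad
\pi_j=j^{-\eps}-(j+1)^{-\eps}\ge\tfrac\eps4j^{-1-\eps},\qquad
c_0=\frac{\eps T^{-\eps}}{8qC_1}.
\]
Here $\psi$ is the density of $TU^{1/\eps}$, and the decreasing sequence $(\pi_j)$ is the law of
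$\lfloor U^{-1/\eps}\rfloor$.

The scheme builds a path $Z$ out of pieces, starting from $t_0=0$ and $Z(0)=x$. As long as $t_n<T$, it
performs the following step.
\begin{enumerate}
\item[(S1)] Compute $\Lambda_n=(1\vee|Z(t_n)|_\alpha)+C_1+1$ and $K_n=L\Lambda_n^q$. In the summable case
put $J_n=\infty$ and $\sigma_n=4/\eps$. Otherwise put
$J_n=N\vee\lceil(K_n/c_0)^{1/(\rho\eps)}\rceil$ and $\sigma_n=1/\pi_{J_n}$. Set
\[
h_n=\Big(\frac{c_0}{K_n\sigma_n}\Big)^{1/\eps}\le1,\qquad
\theta_n=(t_n+h_n)\wedge\min\{T_i:T_i>t_n\}.
\]
\item[(S2)] Using a fresh Gaussian sequence, propose a piece $(\zeta_n,O^n)$ with horizon
$\theta_n-t_n$. Put $t_{n+1}=t_n+\zeta_n$ and
\[
Z_j(s)=e^{-\lambda_j(s-t_n)}Z_j(t_n)+O^n_j(0,s-t_n),\qquad s\in[t_n,t_{n+1}].
\]
\item[(S3)] Draw a Poisson variable $P$ with mean $2$, and call $P$ times the estimator
$\widehat G_n\in[-1,1]$ of Lemma \ref{lem:G} below. Accept the piece with probability
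$\prod_{i\le P}\frac12(1+\widehat G_n^{(i)})$. If it is rejected, discard it and return to (S2).
\end{enumerate}
Let $M$ be the first $n$ with $t_n=T$. No step passes an output time, so each $T_i$ is one of the $t_n$
when $M<\infty$. The output is $(Z_j(T_i))_{j\le N,\,i\le m}$.

Step (S1) is a finite computation. Indeed,
\begin{equation}\label{eq:Z}
Z_j(t_n)=e^{-\lambda_jt_n}x_j+\sum_{l<n}e^{-\lambda_j(t_n-t_{l+1})}O_j^l(0,\zeta_l),\qquad
\lambda_j^\alpha|Z_j(t_n)|\le(|x|_{1/2}+nC_1)j^{-\rho\eps}.
\end{equation}
So each coordinate can be evaluated exactly, and only $O((n+1)^{1/(\rho\eps)})$ of them matter for
$1\vee|Z(t_n)|_\alpha$. By \eqref{eq:eps}, the parameters satisfy
\begin{equation}\label{eq:par}
K_n\le K_n\sigma_n=c_0h_n^{-\eps},\qquad
\lambda_j^{5\eps-\frac12-\beta}\le\sigma_n\pi_j\ \ (j\le J_n),\qquad
K_n\le c_0\lambda_j^\eps\ \ (j>J_n).
\end{equation}

Subsection \ref{sub:delay} associates with $Z$ a process $Y$ that agrees with it at the output times.
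Subsection \ref{sub:est} constructs $\widehat G_n$. Subsection \ref{sub:law} shows that (S3) makes $Y$ a
solution of \eqref{eq:mild}, and bounds $M$. The main theorem follows in Subsection \ref{sub:main}.

\subsection{Estimates for an equation with delayed drift}\label{sub:delay}

In this subsection and the next, pieces are given on $[0,t_{n+1}]$, the last one being a proposal. For
$r\in[t_l,t_{l+1})$ write $\Lambda(r),K(r),J(r),\theta(r)$ for $\Lambda_l,K_l,J_l,\theta_l$, and let
$\delta(r)=\theta(r)-r\in(0,h_l]$. Lemma \ref{lem:piece}(iii) gives $|Z(r)|_\alpha\le\Lambda(r)-1$.
Define
\[
\mu_j(r)=\frac{\lambda_j\1_{\{j\le J(r)\}}}{\sinh(\lambda_j\delta(r))},\qquad
b_j(s,r)=\mu_j(r)e^{-\lambda_j(\theta(r)-s)}\1_{\{r<s\le\theta(r)\}},
\]
and, for $s\ge r$,
\begin{equation}\label{eq:Phi}
\Phi_j(s,r)=e^{-\lambda_j(s-r)}-\int_r^se^{-\lambda_j(s-s')}b_j(s',r)\,\dd s' .
\end{equation}
Evaluating the integral gives
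\begin{equation}\label{eq:sinh}
\Phi_j(s,r)=\frac{\sinh(\lambda_j(\theta(r)-s)_+)}{\sinh(\lambda_j\delta(r))}\quad(j\le J(r)),\qquad
\Phi_j(s,r)=e^{-\lambda_j(s-r)}\quad(j>J(r)).
\end{equation}
Thus, for $j\le J(r)$, the forcing $b_j(\cdot,r)$ has from time $\theta(r)$ on the same effect as a unit
impulse at time $r$. In all cases $0\le\Phi_j(s,r)\le e^{-\lambda_j(s-r)}$.

\begin{lem}\label{lem:kernel}
For $r\in[0,t_{n+1})$, $r<s\le T$ and $j\in\N$,
\begin{align}
\Phi_j(s,r)K(r)\lambda_j^{-\beta}&\le\tfrac1{2q}\lambda_j^{-\alpha}\psi(s-r),\label{eq:k1}\\
\mu_j(r)\omega_j(\delta(r))K(r)\lambda_j^{-\beta}&\le\tfrac1{4C_1}\pi_j\psi(\delta(r)),\label{eq:k2}\\
\|b_j(\cdot,r)\|_{L^2(0,T)}&\le\mu_j(r)\omega_j(\delta(r)).\label{eq:k3}
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
We use $e^{-z}\le z^{-c}$ for $z>0$ and $c\in[0,1]$. If $j\le J(r)$, then $\Phi_j(s,r)=0$ unless
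$s-r<\delta(r)$, in which case $K(r)\le c_0(s-r)^{-\eps}$ by \eqref{eq:par}; take $c=1-2\eps$. If
$j>J(r)$, then $K(r)\le c_0\lambda_j^\eps$; take $c=1-\eps$. In both cases the left side of
\eqref{eq:k1} is at most $c_0\lambda_j^{2\eps-1-\beta}(s-r)^{\eps-1}$. Since $1+\beta-2\eps\ge\alpha$,
\eqref{eq:k1} follows.

For \eqref{eq:k2} let $j\le J(r)$ and $\delta=\delta(r)$. From
$z/\sinh z\le1\wedge(2/z)\le2z^{4\eps-1/2}$ we obtain
\[
\mu_j(r)\omega_j(\delta)\le2\delta^{-1}(\lambda_j\delta)^{4\eps-\frac12}
\lambda_j^\eps\delta^{\frac12-2\eps}=2\lambda_j^{5\eps-\frac12}\delta^{2\eps-1}.
\]
By \eqref{eq:par}, the left side of \eqref{eq:k2} is then at most $2c_0\pi_j\delta^{\eps-1}$, as
required. Finally, \eqref{eq:k3} follows from
$\int_0^\delta e^{-2\lambda_js}\,\dd s\le\delta\wedge\lambda_j^{-1}\le\omega_j(\delta)^2$.
\end{proof}

Consider the equation
\begin{equation}\label{eq:Y}
Y_j(s)=Z_j(s)+\int_0^s\Phi_j(s,r)F_j(Y(r))\,\dd r,\qquad s\in[0,t_{n+1}].
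\end{equation}
By \eqref{eq:Lip} and \eqref{eq:k1}, the Picard iterates started at $Z$ satisfy
\begin{equation}\label{eq:YZ}
|Y(s)-Z(s)|_\alpha\le1\quad(s\le t_{n+1}),\qquad |F(Y(r))|_\beta\le K(r)\quad(r<t_{n+1}).
\end{equation}
The same two estimates and the singular Gronwall argument, with kernel $(s-r)^{\eps-1}$, show that the
iterates converge uniformly in $V_\alpha$ and that their limit $Y$ is the only bounded solution. It
satisfies \eqref{eq:YZ}, and $Y(s)$ depends only on the path of $Z$ and the parameters up to time $s$.
If $r<T_i$, then $\theta(r)\le T_i$. So \eqref{eq:sinh} gives, for $T_i\le t_{n+1}$,
\begin{equation}\label{eq:agree}
Y_j(T_i)=Z_j(T_i)\qquad\text{for }j\le N,\text{ and for all }j\text{ in the summable case}.
\end{equation}

\subsection{Bounded unbiased estimators}\label{sub:est}

The scheme never computes $Y$. It only uses the following estimator.

\begin{lem}\label{lem:cascade}
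For $r\in[0,t_{n+1})$ there is an estimator $\widehat F_j(r)$ of $F_j(Y(r))$ with
$|\widehat F_j(r)|\le K(r)\lambda_j^{-\beta}$. The number of values $Z_i(t_l)$ and of calls to
$\widehat O$ that it uses has all moments bounded by constants depending only on $q$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:cascade}]
For $s\in[t_l,t_{l+1})$ let $\widehat Z_j(s)=e^{-\lambda_j(s-t_l)}Z_j(t_l)+\widehat O^l_j(0,s-t_l)$. This
is an estimator of $Z_j(s)$, bounded by $(\Lambda(s)-1)\lambda_j^{-\alpha}$. Define two procedures
recursively by
\[
\widehat Y_j(s)=\widehat Z_j(s)+2q\chi\,\1_{\{r>0\}}\frac{\Phi_j(s,r)}{\psi(s-r)}\widehat F_j(r),
\qquad
\widehat F_j(r)=c\prod_{l=1}^k\widehat Y_{i_l}(r).
\]
Here $\chi$ is Bernoulli with mean $1/(2q)$, the lag $s-r$ is drawn from $\psi$, and $\widehat F_j(r)$ is
called only if $\chi=1$ and $r>0$. The tuple $(c,k,i_1,\dots,i_k)$ comes from Assumption \ref{ass:F},
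and the $k$ factors are separate calls.

The calls to $\widehat Y$ are dominated by a Galton--Watson process with at most $q$ ancestors, in which
each individual has $q$ children with probability $1/(2q)$ and none otherwise. Its total size has an
exponential moment. Induction from the leaves, using Assumption \ref{ass:F} and \eqref{eq:k1}, gives
$|\widehat Y_j(s)|\le\Lambda(s)\lambda_j^{-\alpha}$ and $|\widehat F_j(r)|\le K(r)\lambda_j^{-\beta}$.

Let $\bar Y_j(s)$ be the conditional mean of $\widehat Y_j(s)$. By conditional independence,
$\widehat F_j(r)$ has conditional mean $F_j(\bar Y(r))$. Hence $\bar Y$ is a bounded solution of
\eqref{eq:Y} on $[0,t_{n+1})$, and $\bar Y=Y$ there.
\end{proof}

Let $\widetilde W_j(s)=Z_j(s)-x_j+\lambda_j\int_0^sZ_j(r)\,\dd r$ be the path that drives $Z_j$. For
$r,r'\in[0,t_{n+1})$ put $s_1=r\vee t_n$, $s_2=\theta(r)\wedge t_{n+1}$ and
\begin{align*}
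A_j(r)&=\int_{t_n}^{t_{n+1}}b_j(s,r)\,\dd\widetilde W_j(s)
=\1_{\{s_1<s_2\}}\,\mu_j(r)e^{-\lambda_j(\theta(r)-s_2)}O^n_j(s_1-t_n,s_2-t_n),\\
D_j(r,r')&=\int_{t_n}^{t_{n+1}}b_j(s,r)b_j(s,r')\,\dd s .
\end{align*}
The last integral is elementary. Extend both functions by zero to all other $r,r'$, and define
\begin{equation}\label{eq:G}
G_n=\sum_j\int A_j(r)F_j(Y(r))\,\dd r
-\frac12\sum_j\iint D_j(r,r')F_j(Y(r))F_j(Y(r'))\,\dd r\,\dd r' .
\end{equation}

\begin{lem}\label{lem:G}
The sums and integrals in \eqref{eq:G} converge absolutely. There is an estimator $\widehat G_n$ of $G_n$
with $|\widehat G_n|\le1$, which makes at most two calls to $\widehat F$ and one further call to
$\widehat O$. In particular $|G_n|\le1$, and given the paths, (S3) accepts with probability $e^{G_n-1}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:G}]
Only times in $\mathcal R=\{r\in[0,t_{n+1}):\theta(r)>t_n\}$ contribute to \eqref{eq:G}. Introduce the
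probability density $\psi_n(r)=\frac12\psi(t_n-r)+\frac12\psi(\theta_n-r)$. For $r\in\mathcal R$, either
$0<t_n-r<\delta(r)$ or $\delta(r)=\theta_n-r$. As $\psi$ decreases on $(0,T]$, we have
$\psi(\delta(r))\le2\psi_n(r)$. So \eqref{eq:k2} gives
\begin{equation}\label{eq:env}
\mu_j(r)\omega_j(\delta(r))K(r)\lambda_j^{-\beta}\le\frac{\pi_j\psi_n(r)}{2C_1},\qquad r\in\mathcal R .
\end{equation}
Let $\widehat A_j(r)$ be $A_j(r)$ with $O^n_j$ replaced by $\widehat O^n_j$. Since $s_2-s_1\le\delta(r)$,
Lemma \ref{lem:piece}(iii) and \eqref{eq:k3} yield
\[
|\widehat A_j(r)|\le C_1\mu_j(r)\omega_j(\delta(r)),\qquad
D_j(r,r')\le\mu_j(r)\omega_j(\delta(r))\,\mu_j(r')\omega_j(\delta(r')).
\]
Draw $j$ from $(\pi_j)$ and $r,r'$ from $\psi_n$, independently, and return
\[
\widehat G_n=\frac{\widehat A_j(r)\widehat F_j(r)}{\pi_j\psi_n(r)}
-\frac{D_j(r,r')\widehat F_j(r)\widehat F_j(r')}{2\pi_j\psi_n(r)\psi_n(r')},
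\]
where a term is zero if one of its times lies outside $\mathcal R$. By \eqref{eq:env}, the two terms are
bounded by $\frac12$ and $\frac18$. The same bounds give absolute convergence in \eqref{eq:G}, and by
conditional independence the conditional mean of $\widehat G_n$ is $G_n$. The acceptance probability is
$\sum_{k\ge0}e^{-2}\frac{2^k}{k!}\big(\frac{1+G_n}2\big)^k=e^{G_n-1}$.
\end{proof}

\subsection{Identification of the law and moment bounds for the number of steps}\label{sub:law}

Take a stochastic basis $(\Omega',(\F_t),\QQ)$ with a cylindrical Wiener process $\widetilde W$. On it,
run (S1) and (S2) without any rejection, building the $n$-th piece from the increments of $\widetilde W$
after $t_n$. Once $t_n=T$, put $t_{n+1}=T$ and $G_n=0$. Then the $t_n$ are stopping times, $Z$ solves the
linear equation driven by $\widetilde W$, and $Y$ is adapted. By the strong Markov property, the
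conditional law of the $n$-th piece given $\F_{t_n}$ is that of a proposal.

\begin{lem}\label{lem:law}
For each $n$, $\PP_n=e^{G_0+\dots+G_{n-1}}\QQ$ is a probability measure, under which the first $n$ pieces
have the same law as the first $n$ accepted pieces of the scheme. Under $\PP_n$ there is a cylindrical
Wiener process $W$ such that $Y=X$ on $[0,t_n]$, where $X$ is the solution of \eqref{eq:mild} driven by
$W$. Given the previously accepted pieces, each proposal is accepted with probability $e^{-1}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:law}]
Let $u_j(s)=\int_0^sb_j(s,r)F_j(Y(r))\,\dd r$ for $s\le t_n$. For each $l<n$, \eqref{eq:k3},
\eqref{eq:YZ} and \eqref{eq:env} give
\begin{equation}\label{eq:u}
\sum_j\|u_j\|_{L^2(t_l,t_{l+1})}\le
\sum_j\int_0^{t_{l+1}}\|b_j(\cdot,r)\|_{L^2(t_l,t_{l+1})}|F_j(Y(r))|\,\dd r\le\tfrac12 .
\end{equation}
On $\{r<t_{l+1}\}$ the variables $\theta(r)$, $J(r)$ and $Y(r)$ are $\F_r$-measurable, and $b_j(s,r)=0$
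for $s\le r$. So $\1_{(t_l,t_{l+1}]}(s)b_j(s,r)F_j(Y(r))$ is predictable in $s$. By \eqref{eq:u} the
stochastic Fubini theorem \cite[Chapter 4]{DPZ} applies, and it shows that
\[
G_l=\sum_j\int_{t_l}^{t_{l+1}}u_j\,\dd\widetilde W_j-\frac12\sum_j\int_{t_l}^{t_{l+1}}u_j^2\,\dd s .
\]
By \eqref{eq:u} and Novikov's criterion, $\E_\QQ[e^{G_l}\mid\F_{t_l}]=1$. Together with Lemma \ref{lem:G},
this shows inductively that a proposal in step $l$ is accepted with probability $e^{-1}$, and that the
accepted piece has conditional density $e^{G_l}$ with respect to the law of a proposal. This proves the
first and last assertions.

By Girsanov's theorem \cite[Chapter 10]{DPZ},
$W=\widetilde W-\int_0^{\cdot\wedge t_n}u(s)\,\dd s$ is a cylindrical Wiener process under $\PP_n$. For
$s\le t_n$, Fubini's theorem and \eqref{eq:Phi} give
\begin{align*}
Z_j(s)-e^{-\lambda_js}x_j-\int_0^se^{-\lambda_j(s-r)}\,\dd W_j(r)
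&=\int_0^se^{-\lambda_j(s-s')}u_j(s')\,\dd s'\\
&=\int_0^s\big(e^{-\lambda_j(s-r)}-\Phi_j(s,r)\big)F_j(Y(r))\,\dd r .
\end{align*}
Adding \eqref{eq:Y} shows that $Y$ satisfies \eqref{eq:mild} on $[0,t_n]$. It is bounded in $V_\alpha$
there, so it equals $X$ by pathwise uniqueness.
\end{proof}

Since $Y$ is the true solution, no separate stability analysis of the scheme is needed. Put $N_*=1$ in
the summable case and $N_*=N$ otherwise.

\begin{lem}\label{lem:M}
There is $\gamma_0>0$ such that $\|M\|_p\le C_pN_*^{\gamma_0}$ for all $p<\infty$, with $C_p$ independent
of $N$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:M}]
By (S1) and $\Lambda_l\ge3$, there is $\gamma_0$ such that $h_l\ge(N_*\Lambda_l)^{-\gamma_0}$. Call step
$l$ \emph{full} if $t_{l+1}=\theta_l$ or $l\ge M$. The accepted piece has density $e^{G_l}\ge e^{-1}$. So,
by Lemma \ref{lem:piece}(i), each step is full with conditional probability at least $1/(2e)>\frac16$. By
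the Azuma--Hoeffding inequality, the probability that at most $n/12$ of the first $n$ steps are full is at
most $e^{-n/72}$.

Let $n\ge24m$ and define $R$ by $T(N_*R)^{\gamma_0}=n/24$. A full step $l<M$ has length $h_l$ or ends at
an output time. If $M>n$ and $\Lambda_l\le R$ for all $l<n$, then at most
$T(N_*R)^{\gamma_0}+m\le n/12$ of the first $n$ steps are full. On the other hand, under $\PP_n$, Lemma
\ref{lem:law} and \eqref{eq:YZ} give $\Lambda_l\le\sup_{t\le T}|X(t)|_\alpha+C_1+2$ for $l<n\wedge M$.
The law of $X$ under $\PP_n$ depends neither on $n$ nor on $N$. By Assumption \ref{ass:M}, for every $p$,
\[
\PP(M>n)\le e^{-n/72}+C_pR^{-p\gamma_0}\le e^{-n/72}+C_p'(N_*^{\gamma_0}/n)^p .
\]
This implies the claim.
\end{proof}

\subsection{Main result: exactness and cost of the scheme}\label{sub:main}

\begin{thm}[Exact simulation]\label{thm:main}
Let Assumptions \ref{ass:A}--\ref{ass:M} hold. The scheme (S1)--(S3) terminates almost surely. On its
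probability space there is a cylindrical Wiener process $W$ on $[0,T]$ such that the solution $X$ of
\eqref{eq:mild} driven by $W$ satisfies, almost surely,
\begin{equation}\label{eq:main}
Z_j(T_i)=X_j(T_i),\qquad j\le N,\quad i\le m .
\end{equation}
There are $\gamma$, independent of $p$ and $N$, and $C_p$, independent of $N$, such that the total cost
satisfies
\[
\|\mathrm{cost}\|_p\le C_pN^\gamma\qquad\text{for all }p<\infty .
\]
In the summable case the steps do not depend on $N$, \eqref{eq:main} holds for all $j\in\N$, and one can
take $\gamma=1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:M}, $M<\infty$ almost surely. So the accepted pieces define $Y$ and
$W=\widetilde W-\int_0^\cdot u(s)\,\dd s$ on $[0,T]$. By Lemma \ref{lem:law}, the law of $(Y,W)$
restricted to $\{M\le n\}$ equals the $\PP_n$-law of $(X,W)$ restricted to $\{t_n=T\}$. Hence the law of
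$(Y,W)$ is within total variation distance $\PP(M>n)$ of the joint law of a solution and its noise. Letting
$n\to\infty$, we see that $W$ is a cylindrical Wiener process and $Y$ is the solution driven by it. Now
\eqref{eq:main} is \eqref{eq:agree}.

We turn to the cost, applying \eqref{eq:sums} to each random sum. Accepted pieces have conditional density
at most $e$ with respect to proposals, so their levels $\ell_*$ have uniformly bounded moments. By
\eqref{eq:Z}, evaluating any one $Z_j(t_l)$ with $l\le n$ therefore costs $O(n+1)$ in every $L^p(\Omega)$.
So does finding the piece that contains a given time. By Lemmas \ref{lem:piece}, \ref{lem:cascade} and
\ref{lem:G}, the same bound holds for one proposal in step $n$ together with its test (S3). The number of
proposals is geometric with mean $e$, and (S1) needs $O((n+1)^{1/(\rho\eps)})$ coordinates. So step $n$
costs at most $C_p(n+1)^{1+1/(\rho\eps)}$ in $L^p(\Omega)$.

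By Lemma \ref{lem:M} and \eqref{eq:sums}, all steps together cost at most $C_pN_*^{\gamma_1}$, where
$\gamma_1=\gamma_0(2+1/(\rho\eps))$. The same bound holds for evaluating each of the $mN$ outputs by
\eqref{eq:Z}. The total is at most $C_pNN_*^{\gamma_1}$.
\end{proof}

\section{Applications}\label{sec:appl}

Assumption \ref{ass:F} is verified by drawing interacting frequencies as follows. Write
$\langle n\rangle=1+|n|_\infty$ for $n\in\Z^d$, where $d\in\{1,2\}$.

\begin{lem}\label{lem:conv}
Let $k\ge0$ be an integer, and let $a,\eta>0$ satisfy $a\le d+\eta$ and $a':=a-k(d+\eta-a)\ge0$. Given
$j\in\Z^d$, one can draw at bounded cost $n_0,\dots,n_k\in\Z^d$ with sum $j$, from a law with explicit
weights $p_j$ such that
\[
\prod_{l=0}^k\langle n_l\rangle^{-a}\le C\langle j\rangle^{-a'}p_j(n_0,\dots,n_k)
\qquad\text{whenever }n_0+\dots+n_k=j .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:conv}]
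Let $\varpi$ be the law of a uniform point of $\{n:\langle n\rangle=\lfloor U^{-1/\eta}\rfloor\}$. Then
$\varpi(n)\ge c\langle n\rangle^{-d-\eta}$. Choose one of the $k+1$ positions uniformly, fill the others
independently from $\varpi$, and fill the chosen one so that the sum is $j$. If $n_l$ is a largest entry
of a tuple with sum $j$, then $\langle n_l\rangle\ge\langle j\rangle/(k+1)$ and
$p_j\ge c\prod_{l'\ne l}\langle n_{l'}\rangle^{-d-\eta}$. Therefore
\[
p_j^{-1}\prod_{l'}\langle n_{l'}\rangle^{-a}
\le C\langle n_l\rangle^{-a}\prod_{l'\ne l}\langle n_{l'}\rangle^{d+\eta-a}
\le C\langle n_l\rangle^{-a'}\le C\langle j\rangle^{-a'}.\qedhere
\]
\end{proof}

\subsection{The stochastic Allen--Cahn equation}

Let $e_j(y)=\sqrt2\sin(j\pi y)$ and $\lambda_j=\pi^2j^2$, so that $\rho=2$. The Gaussian solution of
\eqref{eq:AC} with $f=0$ is described by the functions
\begin{equation}\label{eq:cov}
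\bar u(t,y)=\sum_je^{-\lambda_jt}\langle u_0,e_j\rangle e_j(y),\qquad
\mathcal C(t,y,y')=\sum_j\frac{e^{-\lambda_jt}}{2\lambda_j}e_j(y)e_j(y').
\end{equation}

\begin{thm}\label{thm:AC}
Let $f$ be a polynomial of odd degree with negative leading coefficient, let $u_0\in H_0^1(0,1)$ be given
by its sine coefficients, and let $0<T_1<\dots<T_m$. There is an algorithm, and on its probability space a
solution $X$ of \eqref{eq:AC}, with the following properties.
\begin{enumerate}
\item[(i)] For any $N$ it returns $Y^N_i=P_NX(T_i)$, $i\le m$, and for all $p<\infty$
\[
\|\mathrm{cost}\|_p\le C_pN,\qquad \|X(T_i)-Y_i^N\|_{L^p(\Omega;H)}\le C_pN^{-1/2}.
\]
\item[(ii)] Suppose that the functions \eqref{eq:cov} can be evaluated at unit cost. Then, for any finite
set of sites $y_k\in(0,1)$, it returns all the values $X(T_i,y_k)$, at a cost with all moments finite.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:AC}]
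\emph{Step 1: the nonlinearity.} Write $f(z)=\sum_{k\le q}f_kz^k$ and put $\eta=1/(2q+2)$,
$2\alpha=1-\eta$ and $\beta=\eta/2$. A finite sum $v=\sum_jv_je_j$ can be written as
$v(y)=(\sqrt2\,\mathrm i)^{-1}\sum_{n\ne0}\sgn(n)v_{|n|}e^{\mathrm i\pi ny}$. Hence
\begin{gather*}
\langle v^k,e_j\rangle=\sum_{\substack{n_0+\dots+n_k=j\\ n_1,\dots,n_k\ne0}}
\phi(n_0,\dots,n_k)\prod_{l=1}^kv_{|n_l|},\\
\phi(n_0,\dots,n_k)=-\sqrt2\,\operatorname{Im}\Big[(\sqrt2\,\mathrm i)^{-k}\prod_{l=1}^k\sgn(n_l)
\int_0^1e^{-\mathrm i\pi n_0y}\,\dd y\Big],
\end{gather*}
and $|\phi|\le3\langle n_0\rangle^{-1}$. Lemma \ref{lem:conv} applies with $d=1$ and $a=2\alpha$, and
$a'\ge1-(2q+1)\eta=\eta$ for $k\le q$. In particular the series converges absolutely for $v\in V_\alpha$.
The identity extends to such $v$, since their sine series converge in $L^{q+1}(0,1)$ by the
Hausdorff--Young inequality.

Draw $k$ uniformly from $\{0,\dots,q\}$ and then $(n_0,\dots,n_k)$ from $p_j$. Return $i_l=|n_l|$ and
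$c=(q+1)f_k\phi/p_j$, or the zero monomial if one of $n_1,\dots,n_k$ vanishes. Then
$|c|\prod_l\lambda_{i_l}^{-\alpha}\le Cj^{-\eta}$. So Assumption \ref{ass:F} holds for
$F_j(v)=\langle f(v),e_j\rangle$. Since $\rho(\frac12+\beta)=1+\eta$, we are in the summable case.

\emph{Step 2: moments and proof of (i).} Equation \eqref{eq:AC} has a unique continuous mild solution, and
$\sup_{t\le T}\E\|X(t)\|_{L^\infty}^p<\infty$ for all $p$; see \cite[Proposition 6.2.2]{Cerrai} and, for
cubic $f$, \cite[Theorem 2.6]{Wang}. By the Cauchy--Schwarz inequality,
\[
\Big|\int_0^te^{-\lambda_j(t-r)}F_j(X(r))\,\dd r\Big|\le(2\lambda_j)^{-1/2}\|f(X)\|_{L^2(0,T;H)},
\qquad t\le T.
\]
Together with \eqref{eq:Omom} and $H_0^1\subset V_{1/2}$, this gives Assumption \ref{ass:M}. It also gives
$\|X_j(t)\|_p\le C_p/j$, because $O_j(0,t)$ is Gaussian with variance at most $1/(2\lambda_j)$. Now (i)
follows from Theorem \ref{thm:main} and Minkowski's inequality.

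\emph{Step 3: proof of (ii).} The function $X(T_i)$ is H\"older continuous and vanishes at the boundary,
so its sine series converges everywhere. By \eqref{eq:main} for all $j$, and by \eqref{eq:Z},
\[
X(T_i,y_k)=\bar u(T_i,y_k)+\sum_{l:\,t_{l+1}\le T_i}S^l_{ik},\qquad
S^l_{ik}=\sum_je^{-\lambda_j(T_i-t_{l+1})}O^l_j(0,\zeta_l)e_j(y_k).
\]
Run the scheme and condition on everything it has generated. This fixes $M$, the times $t_l$, and finitely
many entries of the Gaussian sequence $(g_n^l)_{n\in\N}$ of each accepted piece. The remaining entries are
independent standard Gaussians conditioned on $|g_n^l|\le c_n$.

With the times fixed, the vector $S^l=(S^l_{ik})_{i,k}$ has the form $\sum_nv_ng_n^l$, and each $v_n$ is
computed in $O((\ell_*+1)^2)$ operations. The order of summation is immaterial almost surely, because the
law of the remaining entries is absolutely continuous with respect to their unconditioned law. The matrix
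$\sum_nv_nv_n^\top$ is the covariance of $S^l$ for an unconditioned sequence. Its entries are
\[
\mathcal C(s,y_k,y_{k'})-\mathcal C(s+2\zeta_l,y_k,y_{k'}),\qquad s=T_i+T_{i'}-2t_{l+1}.
\]
Subtract the terms belonging to the generated entries, and sample the rest of $S^l$ by Lemma
\ref{lem:func}, independently for each $l<M$. By \eqref{eq:sums}, the total cost has all moments finite.
\end{proof}

\subsection{The stochastic Burgers and Navier--Stokes equations}

Consider the Burgers equation with space-time white noise and Dirichlet conditions on $(0,1)$,
\begin{equation}\label{eq:B}
\partial_tX=\partial_y^2X+\tfrac12\partial_y(X^2)+\dot W,\qquad X(0)\in H_0^1(0,1).
\end{equation}
Consider also the Navier--Stokes equation for a mean-zero vorticity $w$ on $(\R/2\pi\Z)^2$,
\begin{equation}\label{eq:NS}
\dd w=\big(\nu\Delta w-(\nabla^\perp\Delta^{-1}w)\cdot\nabla w\big)\,\dd t
+\sum_{n\in\Z^2\setminus\{0\}}|n|^{-\varsigma}e_n\,\dd W_n .
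\end{equation}
Here $\nu>0$, $\varsigma>1$, $(e_n)$ is the real trigonometric basis, and the coefficients of the
deterministic initial value satisfy $|w_n(0)|\le C|n|^{-\varsigma-1}$.

\begin{thm}\label{thm:fluid}
For \eqref{eq:B} and for \eqref{eq:NS}, the first $N$ Fourier coefficients of the solution at any finitely
many times can be sampled exactly from their joint law. The cost satisfies
$\|\mathrm{cost}\|_p\le C_pN^\gamma$ for some $\gamma$ and all $p<\infty$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:fluid}]
We check the assumptions of Theorem \ref{thm:main}. For \eqref{eq:B},
\[
F_j(v)=\frac{\pi j}{2\sqrt2}\sum_{\substack{n_0+n_1=j\\ n_0,n_1\ne0}}\sgn(n_0n_1)\,v_{|n_0|}v_{|n_1|}.
\]
Lemma \ref{lem:conv} with $d=k=1$, $a=\frac34$ and $\eta=\frac14$ has $a'=\frac14$. It gives Assumption
\ref{ass:F} with $q=2$, $\alpha=\frac38$ and $\beta=-\frac38$. The mild solution satisfies
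$\E\sup_{t\le T}\|X(t)\|_H^p<\infty$ for all $p$ \cite[Proposition 2.2]{DPD}. Since
$|F_j(v)|\le Cj\|v\|_H^2$, the drift integral in \eqref{eq:mild} is bounded by
$Cj^{-1}\sup_{t\le T}\|X(t)\|_H^2$. With \eqref{eq:Omom}, this gives Assumption \ref{ass:M}.

For \eqref{eq:NS}, enumerate $\Z^2\setminus\{0\}$ along the squares $|n|_\infty=1,2,\dots$. After a linear
change of time, Assumption \ref{ass:A} holds with $\rho=1$, and the coordinates in \eqref{eq:mild} are a
constant multiple of $|n|^\varsigma w_n$. The $n$-th coefficient of the nonlinear term is a sum over
$n_0+n_1=n$ of at most four monomials $w_{\pm n_0}w_{\pm n_1}$. Their coefficients are explicit and
bounded by
\[
C\frac{|n_0^\perp\cdot n_1|}{|n_0|^2}=C\frac{|n_0^\perp\cdot n|}{|n_0|^2}\le C\frac{|n|}{|n_0|}.
\]
Choose $\alpha\in(0,\frac12)$ with $a:=\varsigma+2\alpha>2$. Lemma \ref{lem:conv} with $d=2$, $k=1$ and
$\eta=a-2$ has $a'=a$. Choosing one of the four monomials uniformly, we obtain Assumption \ref{ass:F} with
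the bound $C|n|^{\varsigma+1-a}$, that is, with $\beta=\alpha-\frac12>-\frac12$.

The noise is of trace class and the nonlinear term is orthogonal to $w$. So \eqref{eq:NS} is globally well
posed, and It\^o's formula gives $\E\sup_{t\le T}\|w(t)\|_{L^2}^p<\infty$ for all $p$; see
\cite[Chapter 2]{KS}. Let $R_c=\sup_{t\le T}\sup_n|n|^c|w_n(t)|$. Assumption \ref{ass:M} states that $R_a$
has all moments. For the solution of the linear equation this follows from \eqref{eq:Omom}. The $n$-th
nonlinear coefficient is at most $C|n|\|w\|_{L^2}^2$, and integration in time gains a factor $|n|^{-2}$.
So $R_1$ has all moments. For $c\ge1$ the same coefficient is at most
\[
CR_c^2|n|\sum_{n_0\ne0,n}|n_0|^{-1-c}|n-n_0|^{-c}\le CR_c^2|n|^{1-c}\log(2+|n|),
\]
as one sees by treating $|n_0|\le|n|/2$, $|n-n_0|\le|n|/2$ and the remaining terms separately. Hence, if
$R_c$ has all moments, so does $R_{(c+1/2)\wedge a}$. Finitely many iterations complete the proof.
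\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AGK} L. Anzeletti, M. Gerencs\'er and H. Kremp. Overcoming the spatial order barrier for
nonlinear SPDEs with additive space-time white noise. arXiv:2608.28727, 2026.

\bibitem{BGJK} S. Becker, B. Gess, A. Jentzen and P. E. Kloeden. Strong convergence rates for explicit
space-time discrete numerical approximations of stochastic Allen--Cahn equations. \emph{Stoch. Partial
Differ. Equ. Anal. Comput.}, 11:211--268, 2023.

\bibitem{BPRF} A. Beskos, O. Papaspiliopoulos, G. O. Roberts and P. Fearnhead. Exact and computationally
efficient likelihood-based estimation for discretely observed diffusion processes. \emph{J. R. Stat. Soc.
Ser. B}, 68:333--382, 2006.

\bibitem{BR} A. Beskos and G. O. Roberts. Exact simulation of diffusions. \emph{Ann. Appl. Probab.},
15:2422--2444, 2005.

\bibitem{BCD} J. Blanchet, X. Chen and J. Dong. $\varepsilon$-strong simulation for multidimensional
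stochastic differential equations via rough path analysis. \emph{Ann. Appl. Probab.}, 27:275--336, 2017.

\bibitem{BJL} J. Blanchet, J. Jin and H. Liu. Exact simulation of multivariate diffusions and bridges.
arXiv:2610.11330, 2026.

\bibitem{BZ} J. Blanchet and F. Zhang. Exact simulation for multivariate It\^o diffusions. \emph{Adv. Appl.
Probab.}, 52:1003--1034, 2020.

\bibitem{BRT} D. Bl\"omker, M. Romito and R. Tribe. A probabilistic representation for the solutions to some
non-linear PDEs using pruned branching trees. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.},
43:175--192, 2007.

\bibitem{Cerrai} S. Cerrai. \emph{Second Order PDE's in Finite and Infinite Dimension}. Lecture Notes in
Math. 1762, Springer, 2001.

\bibitem{CCRZ} F. Chen, S. Chewi, A. Rakhlin and M. S. Zhang. Exact simulation of diffusions and improved
algorithms for log-concave sampling. arXiv:2608.05022, 2026.

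\bibitem{CH} N. Chen and Z. Huang. Localization and exact simulation of Brownian motion-driven stochastic
differential equations. \emph{Math. Oper. Res.}, 38:591--616, 2013.

\bibitem{DPD} G. Da Prato and A. Debussche. $m$-dissipativity of Kolmogorov operators corresponding to
Burgers equations with space-time white noise. \emph{Potential Anal.}, 26:31--55, 2007.

\bibitem{DPZ} G. Da Prato and J. Zabczyk. \emph{Stochastic Equations in Infinite Dimensions}. Second
edition, Cambridge University Press, 2014.

\bibitem{DG} A. M. Davie and J. G. Gaines. Convergence of numerical schemes for the solution of parabolic
stochastic partial differential equations. \emph{Math. Comp.}, 70:121--134, 2001.

\bibitem{Dev} L. Devroye. \emph{Non-Uniform Random Variate Generation}. Springer, 1986.

\bibitem{DGK} A. Djurdjevac, M. Gerencs\'er and H. Kremp. Higher order approximation of nonlinear SPDEs with
additive space-time white noise. arXiv:2406.03058, 2024.

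\bibitem{JK} A. Jentzen and P. E. Kloeden. Overcoming the order barrier in the numerical approximation of
stochastic partial differential equations with additive space-time noise. \emph{Proc. R. Soc. A},
465:649--667, 2009.

\bibitem{KLM} R. M. Karp, M. Luby and N. Madras. Monte-Carlo approximation algorithms for enumeration
problems. \emph{J. Algorithms}, 10:429--448, 1989.

\bibitem{KS} S. Kuksin and A. Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge
University Press, 2012.

\bibitem{LJS} Y. Le Jan and A.-S. Sznitman. Stochastic cascades and 3-dimensional Navier--Stokes equations.
\emph{Probab. Theory Related Fields}, 109:343--366, 1997.

\bibitem{MS} J. C. Mattingly and T. M. Suidan. The small scales of the stochastic Navier--Stokes equations
under rough forcing. \emph{J. Stat. Phys.}, 118:343--364, 2005.

\bibitem{RG} C.-H. Rhee and P. W. Glynn. Unbiased estimation with square root convergence for SDE models.
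\emph{Oper. Res.}, 63:1026--1043, 2015.

\bibitem{Wang} X. Wang. An efficient explicit full-discrete scheme for strong approximation of stochastic
Allen--Cahn equation. \emph{Stochastic Process. Appl.}, 130:6271--6299, 2020. arXiv:1802.09413.

\end{thebibliography}

\end{document}
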